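\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\II}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.}}{\hspace*{\fill}$\square$\par\medskip}
\newtheorem{Thm}{Theorem}[section]
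\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}
\title{Existence of Massive Relativistic Anyons in d=2+1}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a local relativistic quantum field theory in three-dimensional Minkowski space which has a mass gap and contains a particle of fractional spin. The model is quantum electrodynamics with a large number $N$ of two-component fermions, with all cutoffs removed. The charged sector is irreducible, Poincar\'e covariant and localizable in space-like cones, and it has an isolated mass shell of finite multiplicity. Its spin is exactly $\frac12-\frac1N$ modulo one.
\end{abstract}

\section*{Introduction}
In three-dimensional spacetime the spin of a particle may be any real number, and its statistics may be governed by the braid group~\cite{LM,Wil}. Local quantum physics has room for such particles, called Anyons, because a massive charge need only be localizable in space-like cones~\cite{BuF}. Their general theory is well developed. It comprises statistics~\cite{FRS}, scattering~\cite{FM2,FGR}, the spin-statistics theorem~\cite{Longo,MuSS}, and Mund's Bisognano-Wichmann and CPT theorems~\cite{MuCPT}.

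These results take the charged sector as given. To our knowledge, no local relativistic theory has been shown to possess a sector of fractional spin. There is a structural reason: Anyons cannot be free~\cite{MuNoGo}, and in fact must scatter~\cite{BrosMund}. The known constructions are lattice models~\cite{FM1,Lue}, which are not Poincar\'e covariant, and deformations of free fields~\cite{Pla}, which are localized only in wedges. The paper~\cite{Mar} is a recent review. The purpose of this article is to prove that massive relativistic Anyons exist.

The physical mechanism is well known. Massive two-component fermions induce a Chern-Simons term~\cite{Red}, which is not renormalized beyond one loop~\cite{CH}. This term makes the photon massive~\cite{DJT} and attaches magnetic flux to every charge, and the composite has fractional spin. We shall establish this picture for quantum electrodynamics with $N$ such fermions. On the constructive side, the closest earlier work is Dimock's proof of ultraviolet stability for three-dimensional electrodynamics in a finite volume~\cite{Dim}. We do not use it.

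Three difficulties have to be overcome. Firstly, the ultraviolet limit must be controlled in a form which is local and gauge invariant. We expand the fermion determinant in random walks, in the manner of Balaban~\cite{Bal}, and define the Dirac operator in the rough gauge field by a simple paracontrolled ansatz~\cite{GIP,AC}. Stability then follows from a deterministic estimate and Talagrand's transport inequality~\cite{Tal}. This step is related to the variational method of~\cite{BG}.

Secondly, the Chern-Simons term is imaginary and dominates at long distances. The mass gap is thus produced by oscillations, which absolute values destroy. Our main tool is the observation that the complex Gaussian measure, restricted to the gauge invariant functions of a region, is dominated by a positive one up to a factor exponential in the volume of that region, whatever its shape (Lemma~\ref{Dom}). This is enough for a cluster expansion.

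Thirdly, charged states need strings which extend to infinity. Following Fr\"ohlich and Marchetti~\cite{FM1}, we spread the strings over Euclidean cones. Reflection positivity fixes the phase of their self-linking, and this phase turns out to be rotation invariant only up to a cocycle. The cocycle is the fractional spin.

The plan is this. Section~\ref{secSet} defines the model and states the result, Theorem~\ref{Main}. Sections~\ref{secDet} and~\ref{secGauss} treat the fermion determinant and the complex Gaussian measure, and Section~\ref{secVol} takes the infinite volume limit. In Section~\ref{secSpin} we construct the charged states and compute their spin. Section~\ref{secShell} establishes the mass shell by a renewal argument of Ornstein-Zernike type, compare~\cite{BrFr}. In Section~\ref{secObs} we construct the local observables and complete the proof. Two technical points are deferred to appendices.

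\section{General Setting and Result}\label{secSet}
\paragraph{Observables and Sectors.}
By a {\em massive local theory} we mean a local net $\calO\mapsto\calA(\calO)$ of von Neumann algebras over three-dimensional Minkowski space. It is covariant under a positive energy representation of the Poincar\'e group, and has a unique cyclic vacuum vector $\Omega$ and a mass gap. The defining representation is denoted by $\pi_0$. For a space-like cone $C$, we write $\calA(C')$ for the $C^*$-algebra generated by the local algebras in its causal complement. A covariant representation $\pi$ comes with a unitary representation $U_\pi$ of the universal covering of the Poincar\'e group. The rotations in this group are denoted by $\tilde r(\cdot)$, and $H_m$ is the positive mass shell.

\paragraph{The Model.}
We work in Euclidean space, with time $x_0$, and at first on a torus of side $\ell$. Spinors have two components and are antiperiodic in time. The $\gamma_\mu$ are Pauli matrices. For a real gauge field $a$ let
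\[
F:=\curl a,\qquad D_a:=\gamma\cdot(\nabla+ia),\qquad S_{a,M}:=(D_a+M)^{-1}.
\]
Since $D_a$ is skew-adjoint, $\|S_{a,M}\|\le1/M$. The fermions have mass one. The model is given formally by the weight
\begin{equation}\label{eqModel}
\Det(a)^N\exp\Big(-\frac{1}{2g^2}\int|F|^2\Big),\qquad g^2=\frac\lambda N .
\end{equation}
The second factor is the Maxwell measure. Under it, $a$ is the sum of a transverse Gaussian field of spatial and temporal average zero and of a constant field, uniformly distributed modulo $(2\pi/\ell)\II^3$. The renormalized determinant is
\[
\Det(a):={\det}_4(1+iS_{0,1}\gamma\cdot a)\;e^{-\frac12\la a,\Pi^\ell a\ra}.
\]
Here ${\det}_4$ is the regularized determinant~\cite{BSimon}, and $\Pi^\ell$ is the one-loop vacuum polarization of the torus, with its infinite volume value at zero momentum subtracted. In infinite volume the subtracted polarization is transverse. It is the function
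\begin{equation}\label{eqPi}
\Pi(k)=\frac1{8\pi}\Big(2+(k+2i)^2\,\frac{\arctan(k/2)}{k}\Big)=\frac{ik}{4\pi}+\frac{k^2}{12\pi}+\dots
\end{equation}
of the self-adjoint operator $k=\curl$. This is the standard one-loop formula~\cite{DJT}, with the even and odd parts combined. The sign of $i$ is reversed by $\gamma\to-\gamma$, and we choose it as written.

\paragraph{Result.}
\begin{Thm}[Existence of Anyons.]\label{Main}
Let $\lambda>0$ be sufficiently small and $N\ge N_0(\lambda)$. Then the ultraviolet and infinite volume limits of the model~\eqref{eqModel} exist, and its field strength generates a massive local theory $\calA$. This theory has an irreducible covariant representation $\pi$ with the following properties.

\noindent i) There are $0<m<m'$ such that the energy-momentum spectrum contains $H_m$ and is contained in $H_m\cup\{p^2\ge m'^2,\ p_0>0\}$. The mass $m$ has finite multiplicity.

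\noindent ii) For every space-like cone $C$, the restrictions of $\pi$ and $\pi_0$ to $\calA(C')$ are unitarily equivalent.

\noindent iii) There holds $U_\pi(\tilde r(2\pi))=-e^{-2\pi i/N}$. Thus all particles in this sector have spin $\frac12-\frac1N$ modulo one.
\end{Thm}
The sector also carries the magnetic flux $4\pi/N$ (Lemma~\ref{Flux}). The theorem is a statement about spin and localization. The statistics parameter of a sector is usually defined under the further assumption of Haag duality for space-like cones, and in that framework fractional spin is equivalent to braid group statistics~\cite{FM2,Longo,MuSS}. We do not prove cone duality here. Nor do we prove asymptotic completeness, or that the finitely many spins on $H_m$ agree as real numbers, both of which are assumed in~\cite{MuCPT}.

\paragraph{Conventions.}
We put $\kappa:=4\pi/N$. Parameters are chosen in the order $L,\lambda,\mu,R,N,\ell$, each large or small depending on its predecessors. Constants, including those implicit in $\lesssim$, may depend on $L$, and from Section~\ref{secVol} on also on $\lambda$. They never depend on $N$ or $\ell$, and they depend on $R$ only if written $C_R$.

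A {\em cell} is a cube of the lattice $(L\II)^3$, with $L$ an integer. More generally, we admit the Voronoi cells of any maximal $L$-separated set. For a set $X$ of cells, $|X|$ is their number. At most $e^{c_0n}$ connected sets of $n$ cells contain a given cell, with $c_0$ absolute. We put $\alpha:=c_0+10$.

A {\em current} is a real vector field $J$, and $a(J):=\int a\cdot J$. It is {\em conserved} if its divergence vanishes. A functional of $a$ is {\em localized} in a set if it is gauge invariant and depends only on $a$ in that set. For a random field this means that it is measurable with respect to the $a(J)$, where $J$ is conserved and supported in the set.

\section{The Fermion Determinant}\label{secDet}
We call a Gaussian field {\em admissible} if it arises from transverse white noise by a real even Fourier multiplier, bounded by $2g/|p|$ and vanishing at $p=0$. All admissible fields are defined with the same noise, and convergence of such fields means pointwise convergence of the multipliers. Estimates are proved for smooth fields, uniformly, and then passed to the limit.

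\paragraph{Local Resolvents.}
Fix a smooth radial probability density $\rho$ supported in the unit ball, and let $\rho_y:=\rho(\cdot-y)$. We denote by $[y',y]$ the unit current along the segment from $y'$ to $y$, convolved with $\rho$. Let
\[
\varphi_y(x):=\int\rho_y(z)\Big(\int_z^xa\Big)dz,
\]
the inner integral being along the segment. Under $a\to a+\nabla f$ this changes by $f(x)-(\rho*f)(y)$. Let $\chi_y$ and $\zeta_y$ be smooth radial cutoffs about $y$, which fall from $1$ to $0$ between the radii $L,L+1$ and $L+2,L+3$, respectively. On $\RR^3$ we define
\[
a^y:=\zeta_ya+\varphi_y\nabla\zeta_y,\qquad S_y(a):=S_{a^y,1}.
\]
A gauge transformation changes $a^y$ by the gradient of $\zeta_y\,(f-(\rho*f)(y))$. Hence $S_y$ is gauge covariant between points where $\zeta_y=1$. We write $\|\cdot\|_{16}$ for the Schatten norm of order $16$.

\begin{Lem}\label{Local}
There is a functional $\xi_y(a)\ge0$, homogeneous of degree one, with the following properties. Here $a,h$ are smooth and real, and $\eta$ is the $H^1$ norm of $h$ on $B(y,L+4)$.

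\noindent i) For admissible $a$, $\|\xi_y\|_{L^q}\le C_q\,g$ for all $q<\infty$. Along convergent sequences of admissible fields, $S_y$ converges in probability as an operator from $L^2$ to $H^{1/4}$. So do its Taylor coefficients.

\noindent ii) For some $\delta>0$, the map $(z,z')\mapsto S_y(za+z'h)$ is analytic and bounded on $|z|\xi_y(a)+|z'|\eta<\delta$, with values in the operators from $H^{-1/4}$ to $H^{1/4}$.

\noindent iii) $\|\chi_yS_y(a+h)\|_{16}^{16}\lesssim(1+\xi_y(a))^8+\eta^2$.
\end{Lem}
\begin{Proof}
Let $\Lambda_M:=(M^2-\Delta)^{1/2}$. In Appendix~\ref{appRough} we define a homogeneous functional $[\![b]\!]$ such that, for dyadic $M\ge1$ and complex fields $b,c$,
\begin{equation}\label{eqRough}
\|\Lambda_M^{1/4}S_{b+c,M}\Lambda_M^{1/4}\|\lesssim M^{-1/2}\qquad\text{if}\quad[\![b]\!]\le\delta M^{3/8},\quad\|c\|_{L^6}\le\delta M^{1/2}.
\end{equation}
Let $\xi_y$ be the sum of $[\![\zeta_ya]\!]$ and the $L^{12}$ norm of $\varphi_y$ on $B(y,L+4)$. The moment bounds and convergence for the first summand are proved in that appendix. For the second, note that $\varphi_y(x)=a(J_x)$ with $|J_x(x')|\lesssim|x'-x|^{-2}$, so $J_x$ is bounded in $L^{6/5}\subset H^{-1}$. The resolvents therefore converge for large $M$. Convergence for $M=1$ follows from $S_1=S_M(1-(M-1)S_M)^{-1}$. This proves $i)$.

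The operators $f\mapsto\int\rho_y(z)f(z+s(\cdot-z))\,dz$ are bounded on $L^2(B(y,L+4))$, uniformly in $s\in[0,1]$. Hence $\|h^y\|_{H^1}\lesssim\eta$. Since $H^1\subset L^6$, $ii)$ follows from~\eqref{eqRough} with $M=1$.

For $iii)$, choose a dyadic $M_0\lesssim(1+\xi_y)^{8/3}$ above which $a^y$ satisfies the conditions of~\eqref{eqRough} with $\delta/2$. For a cube $Q$ of side $1/M$, write $S:=S_{a^y+h^y,M}$ and
\[
n(Q):=M^{16}\|1_QS\|_{16}^{16},\qquad E(Q):=M^{-1}\|\nabla h^y\|^2_{L^2(4Q)}.
\]
Let $\chi_Q$ be a cutoff equal to $1$ on $Q$ and supported in $2Q$. If $S'$ is the resolvent of a field which agrees with $a^y+h^y$ on $2Q$, then
\begin{equation}\label{eqIMS}
\chi_QS=S'\big(\chi_Q+(\gamma\cdot\nabla\chi_Q)S\big).
\end{equation}
As $Q$ runs through a grid, the operators in brackets form a bounded column. Taking $S'=S$ and using the resolvent identity in $M$, we obtain
\begin{equation}\label{eqSub}
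n(Q)\lesssim\sum_{Q'\subset Q}n(Q')
\end{equation}
for the subdivision of $Q$ into $n^3$ equal cubes, with a constant independent of $n$.

Suppose next that $M\ge M_0$ and $E(Q)$ is small. Let $\bar h$ be the average of $h^y$ on $4Q$. In $S'$, replace $h^y$ by $\bar h$ plus a cutoff of $h^y-\bar h$. The constant $\bar h$ is a pure gauge, and the rest has $L^6$ norm $\lesssim(ME(Q))^{1/2}$. Now~\eqref{eqRough}, \eqref{eqIMS} and the Kato-Seiler-Simon bound $\|1_Q\Lambda_M^{-1/4}\|_{16}\lesssim M^{-1/4}$ give $n(Q)\lesssim1$.

Under subdivision, $\sum E(Q')\lesssim E(Q)/n$. Taking $n$ of order $1+E(Q)$ thus gives $n(Q)\lesssim1+E(Q)^\beta$ with $\beta=3$, for all $M\ge M_0$. If such a bound holds with some $\beta\ge1$, then~\eqref{eqSub} gives $n(Q)\lesssim n^3+(E(Q)/n)^\beta$. Optimizing $n$ improves $\beta$ to $3\beta/(3+\beta)$. Two such steps lead to $\beta=1$. Finally, subdivide the unit cubes meeting the support of $\chi_y$ into cubes of side $1/M_0$. This yields the bound $M_0^3+\eta^2$.
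\end{Proof}

\paragraph{Random Walks.}
Let $G_y:=\chi_yS_y\rho_y$ and $T_y:=-(\gamma\cdot\nabla\chi_y)S_y\rho_y$. Then $S_{a,1}\rho_y=G_y+S_{a,1}T_y$. Conjugation with the weight $\exp((1-1/L)|x-y|)$ changes the Dirac operator by a term of norm $1-1/L$. Therefore
\begin{equation}\label{eqCT}
\|T_y\|\le CLe^{-L}\qquad\text{for every real }a,
\end{equation}
with $C$ absolute. For large $L$ we can iterate:
\begin{equation}\label{eqWalk}
S_{a,1}=\sum_{r\ge0}\int G_{y_r}T_{y_{r-1}}\cdots T_{y_0}\,dy_0\cdots dy_r .
\end{equation}
Only steps of length at most $L+2$ contribute. Including the volume of a step, each step costs a factor $\eps:=C'L^4e^{-L}$.

Consequently $\Tr S_{a,1}^{16}$ is an integral over closed walks $\omega=(y_1,\dots,y_r)$ with $16$ factors $G$ and $r-16$ factors $T$. By charge conjugation it is even in $a$. We may therefore replace the trace belonging to $\omega$ by its even part $t_\omega(a)$, which is gauge invariant. If $\omega$ is contractible, let $Y_\omega$ be $t_\omega$ minus its Taylor polynomial of degree two. If $\omega$ winds around the torus, let $Y_\omega:=t_\omega-t_\omega(0)$. With $a_M(x):=M^{-1}a(x/M)$ there holds, for smooth $a$,
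\begin{equation}\label{eqLogDet}
\log\Det(a)=-\tfrac12\la a,\Pi(\curl)a\ra-\int_1^\infty\Big(1-\frac1M\Big)^{15}\frac{dM}M\int Y_\omega(a_M)\,d\omega .
\end{equation}
Indeed, the $16$th derivative of $\log{\det}_4$ with respect to the mass is $-15!$ times the part of $\Tr S_{a,M}^{16}=M^{-16}\Tr S_{a_M,1}^{16}$ of order at least four in $a$. We integrate it from $M=\infty$, where $\log{\det}_4=O(1/M)$. By Poisson summation, the quadratic terms of the winding walks account for $\Pi^\ell-\Pi$.

The {\em support} of $(M,\omega)$ is the set $X$ of cells which meet one of the balls $M^{-1}B(y_i,L+4)$. It is connected, and $|X|\le C_0r$ with $C_0$ absolute. Let $U_X$ be $N$ times the contribution of the pairs with support $X$ to~\eqref{eqLogDet}. It is localized in $X$. We now fix $L$ so large that $\eps^{1/8C_0}\le e^{-\alpha-1}$.

\paragraph{Stability.}
The expectation of $U_X$ diverges in the ultraviolet limit. Its variation under shifts does not.

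\begin{Prop}\label{Shift}
There are functionals $Z_X\ge0$ and quadratic forms $H_X\ge0$ such that
\begin{equation}\label{eqShift}
|U_X(a+gh)-U_X(a)|\lesssim\lambda e^{-(\alpha+1)|X|}\Big(g^2Z_X(a)+g^2H_X(h)+\min\big(H_X(h),g^2H_X(h)^2\big)\Big).
\end{equation}
They satisfy $\EE Z_X\le1$ for admissible $a$, and $\sum_XH_X(h)\lesssim\|\nabla h\|^2$.
\end{Prop}
\begin{Proof}
Let $\omega$ be contractible. Let $\xi:=\sum_i\xi_{y_i}(a)$, and let $\eta$ be the $L^2$ norm of $\nabla h$ on the ball of radius $r(L+4)$ about $y_1$. By gauge invariance we may subtract from $h$ its average on that ball. By the Sobolev-Poincar\'e inequality, $\eta$ then dominates the local norms of $h$ in Lemma~\ref{Local}. Up to the factor $(2CLe^{-L})^r$ from~\eqref{eqCT}, we claim that
\[
|Y_\omega(a+h)-Y_\omega(a)|\lesssim\xi^3\eta+\xi^8+\min(\eta^2,\eta^4).
\]
For small $\xi+\eta$, $Y_\omega$ is analytic and vanishes to fourth order, so the difference is $\lesssim(\xi+\eta)^3\eta$. Otherwise each of the two terms is $\lesssim(1+\xi)^8+\eta^2$, by Lemma~\ref{Local} and H\"older's inequality for Schatten norms. In both cases the claim follows.

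We apply it to $a_M$ and $(gh)_M$. The field $a_M$ is admissible with $g$ replaced by $gM^{-1/2}$. Thus $\xi=gM^{-1/2}\hat\xi$, where the moments of $\hat\xi$ are bounded by powers of $r$. Likewise $\eta=gM^{-1/2}\hat\eta$, where $\hat\eta$ is the norm of $\nabla h$ on the ball shrunk by $1/M$. Since $Ng^2=\lambda$, the product of $N$ with the above bound is
\[
\lesssim\lambda\Big(g^2M^{-7/2}(\hat\xi^6+\hat\xi^8)+M^{-1/2}\big(g^2\hat\eta^2+\min(\hat\eta^2,g^2\hat\eta^4)\big)\Big).
\]
The point $y_1$ ranges over a volume $\lesssim M^3|X|$, and $\int\hat\eta^2dy_1\lesssim r^3\|\nabla h\|^2_{L^2(B_r)}$. Here $B_r$ is a ball of radius $Cr$ about a point of $X$, with $h$ lifted periodically. So every term is at most of order $M^{-1/2}$, and is integrable against $dM/M$. Summing over $r\ge|X|/C_0$ gives~\eqref{eqShift}, with
\[
H_X(h):=\sum_{r\ge|X|/C_0}\eps^{r/4}\|\nabla h\|^2_{L^2(B_r)}.
\]
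These forms are summable over $X$ by the choice of $L$.

A winding walk has $r\ge cM\ell$. For large $\ell$, a factor $\eps^{r/8}$ then compensates the powers of $N$ and $M$. By Lemma~\ref{Local}~$iii)$, the winding part of $U_X(a+gh)$ is itself bounded by the right hand side of~\eqref{eqShift}, uniformly in the constant mode of $a$.
\end{Proof}
Talagrand's inequality~\cite{Tal}, in its dual form~\cite{BoGo}, states the following for a Gaussian measure. If $f(a+h)\le Z(a)+\frac12|h|^2$ for all $a$ and all Cameron-Martin vectors $h$, with $|h|$ the Cameron-Martin norm, then $\log\EE e^f\le\EE Z$. For admissible fields this gives
\begin{equation}\label{eqTal}
f(a+gh)\le Z(a)+\tfrac18\|\nabla h\|^2\ \text{ for all }a,h\qquad\Longrightarrow\qquad\log\EE e^f\le\EE Z .
\end{equation}
Apply it to $f=\pm c\lambda^{-1}e^{(\alpha+1)|X|}(U_X-\EE U_X)$. We get $\EE e^{\pm f}\le1+Cg^2$, and hence
\begin{equation}\label{eqVar}
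\|U_X-\EE U_X\|_{L^2}\lesssim\lambda g\,e^{-(\alpha+1)|X|}.
\end{equation}
For the contribution of large $M$ or large $r$ the constant in this bound is small. The other contributions converge by Lemma~\ref{Local}. Therefore $U_X-\EE U_X$ converges in $L^2$ along every convergent sequence of admissible fields. Mollifiers of small support show that the limit is localized in $X$.

\section{The Complex Gaussian Measure}\label{secGauss}
The quadratic part of the action is $\la a,Q(\curl)a\ra/2g^2$, where $Q(k):=k^2+\lambda\Pi(k)$. We first approximate it by an action whose covariance is the linking form plus a term of finite range.

\begin{Lem}\label{Range}
For small $\lambda$ there is $\mu\in(0,1/L]$ such that, for large $R$, one can write $Q=Q_0+k^2q_0$ with the following properties. Firstly,
\[
g^2/Q_0(k)=-i\kappa/k+g^2f_0(k),
\]
where $f_0$ is bounded uniformly in $R$, and $f_0(\curl)$ has range $R$ on conserved currents. Secondly, $q_0(\curl)$ has a smooth kernel, bounded together with any given derivative by $C_\lambda e^{-\mu R/2}e^{-2\mu|x-y|}$. Thirdly, for real $k$,
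\[
Q_0(-k)=\overline{Q_0(k)},\qquad\tfrac12k^2\le\Re Q_0\le2k^2,\qquad|\Im Q_0|\lesssim\lambda\min(|k|,1).
\]
\end{Lem}
\begin{Proof}
By~\eqref{eqPi}, $\Pi(k)/k$ is analytic and bounded for $|\Im k|\le1$, and has positive imaginary part on the real axis. So $Q(k)/k$ has no zeros in some strip $|\Im k|\le4\mu$. There $f:=1/Q+4\pi i/(\lambda k)$ is analytic, with $f^{(n)}=O(|k|^{-n-1})$. Its Fourier transform in $k$ is thus smooth for $s\neq0$, and decays with all derivatives like $e^{-4\mu|s|}$.

Cut this transform off smoothly between $|s|=R/2$ and $R$. This defines $f_0$, and hence $Q_0$. The range of $f_0(\curl)$ is $R$ because $e^{is\curl}$ solves Maxwell's equations. For $|\Im k|\le3\mu$, the difference $d:=f-f_0$ is $O(e^{-\mu R/2}(1+|k|)^{-n})$ for every $n$. The same is then true of $q_0=-d\,(Q/k)^2/(1-dQ)$, which gives the kernel bound. The last assertions hold for $Q$ by~\eqref{eqPi}, and so for $Q_0$ when $R$ is large.
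\end{Proof}
Let $\EE_*$ be the expectation for the admissible field with covariance $g^2/\Re Q_0$, together with the uniform constant mode. On the torus, $\mathsf T:=\Im Q_0/\Re Q_0$ is a Hilbert-Schmidt operator. So $\exp(-i\la a,\Im Q_0\,a\ra/2g^2)$ is a well-defined phase, with non-zero expectation. Weighting $\EE_*$ with it and normalizing, we obtain a complex Gaussian measure $\la\cdot\ra_0$. For conserved $J\in L^2$ of average zero,
\begin{equation}\label{eqChar}
\la e^{ia(J)}\ra_0=\exp\Big(\frac{i\kappa}2\Lk(J)-\frac{g^2}2\la J,f_0(\curl)J\ra\Big),\qquad\Lk(J):=\la J,\curl^{-1}J\ra .
\end{equation}

\begin{Lem}\label{Dom}
i) Under $\la\cdot\ra_0$, the functionals localized in a convex set embedded in the torus are independent of those localized at distance greater than $R$ from it.

\noindent ii) Let $\lambda$ be small, and let $K$ be localized in a set $X$ of cells. Then, for every conserved current $J$ of average zero,
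\begin{equation}\label{eqDom}
|\la e^{ia(J)}K\ra_0|\le e^{|X|}\;\EE_*|K| .
\end{equation}
Suppose that $X$ lies in a ball of radius $d$, and that $K$ also depends on $n$ further conserved currents in this ball. Then the bound holds with an extra factor $(Cd)^{3n/2}$.
\end{Lem}
\begin{Proof}
Averaging over the constant mode turns a localized functional into one which depends only on currents of average zero in the same set. So we need only consider such currents.

A conserved current $J$ in a convex set is the curl of a field $v$ supported arbitrarily near that set. If $J'$ vanishes there, then $\la J,\curl^{-1}J'\ra=\la v,J'\ra=0$. Together with the finite range of $f_0$, this shows that the covariance of $a(J)$ and $a(J')$ vanishes. This proves $i)$.

For $ii)$ it suffices to treat a finite-dimensional space of currents in $X$, and at first finitely many Fourier modes. In standard Gaussian coordinates $\Xi$ for $\EE_*$, the density of $\la\cdot\ra_0$ is $\det(1+i\mathsf T)^{1/2}e^{-i\Xi\cdot\mathsf T\Xi/2}$. Let $P$ project onto the variables on which $K$ depends, and let $\mathsf T^\perp$ be the compression of $\mathsf T$ to the complement. We integrate over the complement. All terms linear in these variables, including $ia(J)$, are purely imaginary. So the integral has modulus at most $|\det(1+i\mathsf T^\perp)|^{-1/2}$. By Jacobi's identity for complementary minors, the constant in~\eqref{eqDom} is at most
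\[
\big|\det P(1+i\mathsf T)^{-1}P\big|^{-1/2}\le(\det A)^{-1/2}\le e^{\frac12\Tr(A^{-1}-1)},\qquad A:=P(1+\mathsf T^2)^{-1}P .
\]
Here we have used $|\det(A+iB)|\ge\det A$ for real symmetric $B$.

Let $D:=\Re(1/Q_0)$ and $D':=1/\Re Q_0-D$. The trace equals $\sum_n\la e_n,D'e_n\ra$, where the currents $e_n$ are supported in $X$ and orthonormal with respect to $D$. By Lemma~\ref{Range},
\[
D\gtrsim\frac1{1+p^2},\qquad0\le D'\lesssim\frac1{p^2}\min\Big(1,\frac{\lambda^2}{p^2(1+p^2)}\Big).
\]
Thus $\ell^{-3}\sum_p(1+p^2)D'(p)\lesssim\lambda$ for large $\ell$. Choose $\chi$ equal to one near $X$, with $\|\chi\|_{H^1}^2\lesssim|X|$. Since $e_n=\chi e_n$, the trace is
\[
\lesssim\|D'^{1/2}\chi(1-\Delta)^{1/2}\|_{\rm HS}^2\lesssim\lambda|X| .
\]
This gives~\eqref{eqDom}. Applied to the whole ball, the same estimate gives $\|A^{-1}\|\lesssim d^3$. The last assertion follows by interlacing of eigenvalues.
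\end{Proof}

\paragraph{Blocks.}
The interaction relative to $\la\cdot\ra_0$ is a sum of localized even functionals $V_X$. We call their labels {\em blocks}. There are two kinds. For connected $X$ we have $V_X:=U_X-\la U_X\ra_0$, and we put $w_X:=Cg\,e^{-\alpha|X|}$. For pairs $X=(\Delta,\Delta')$ of cells we have
\[
V_X:=-\frac1{2g^2}\la1_\Delta F,\,q_0(\curl)\,1_{\Delta'}F\ra,\qquad w_X:=C_\lambda e^{-\mu R/2}e^{-\mu\diam X}.
\]

\begin{Prop}\label{Blocks}
For every set of distinct blocks, $\EE_*\prod_X|e^{V_X}-1|^2\le\prod_Xw_X^2$.
\end{Prop}
\begin{Proof}
By~\eqref{eqVar} and~\eqref{eqDom}, the centering constants $\la U_X\ra_0$ and $\EE_*U_X$ differ by $O(ge^{-\alpha|X|})$. For a connected block, \eqref{eqShift} and $|e^v-1|\le|v|e^{|v|}$ therefore give
\[
|e^{V_X(a+gh)}-1|\lesssim g\,e^{-\alpha|X|}\exp\big(Z'_X(a)+C\lambda H_X(h)\big),\qquad\EE_*Z'_X\lesssim1 .
\]
For a pair, the smoothness of the kernel gives
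\[
|V_X(a+gh)|\le C_\lambda e^{-\mu R/2}e^{-2\mu\diam X}\big(Z'_X(a)+\|\nabla h\|^2_{L^2(X)}\big).
\]
Hence, for any fixed $c>0$ and large $R$, $|e^{V_X(a+gh)}-1|$ is at most a multiple of $w_X\exp(Z'_X+ce^{-\mu\diam X}\|\nabla h\|^2_{L^2(X)})$. If $\lambda$ and $c$ are small, the quadratic forms in all these exponents add up to at most $\frac1{16}\|\nabla h\|^2$. Now apply~\eqref{eqTal}, and pass to the limit by Fatou's lemma.
\end{Proof}
This fixes $\lambda$. The same argument shows that $\exp\sum V_X$, with the $U_X$ centered, is bounded in $L^2$ uniformly over admissible fields. So the ultraviolet limit of the model~\eqref{eqModel} on the torus is
\begin{equation}\label{eqTorus}
\la K\ra_\ell=\la Ke^{\sum V_X}\ra_0\,\big/\,\la e^{\sum V_X}\ra_0 .
\end{equation}
The next section shows that the denominator does not vanish.

\section{The Infinite Volume Limit}\label{secVol}
A {\em source} is a point $x$ together with a spinor $\psi\in C_0^\infty(B(x,1))$. For two sources let
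\[
\Sigma(a):=\big(e^{-i\varphi_{x'}}\psi',\,S_{a,1}\,e^{-i\varphi_x}\psi\big)_{L^2}
\]
be the propagator of one fermion flavour. The product $e^{ia(J)}\Sigma$ is gauge invariant if $\bar J:=J+[x',x]$ is conserved. We consider such currents $J$, compactly supported and with $\|J\|_{L^2}\le c_*$. The constant $c_*$ is absolute and will be fixed in Section~\ref{secSpin}. From now on $K$ denotes a linear combination of the functionals $e^{F(v)}$, with $v\in L^2$ complex and compactly supported.

\begin{Prop}\label{Limit}
The limits $\la K\ra$ and $\la e^{ia(J)}\Sigma K\ra$ of~\eqref{eqTorus} for $\ell\to\infty$ exist. They are invariant under proper Euclidean motions, and depend continuously on the sources and on the $v$. Moreover:

\noindent i) If $v$ is supported in $n$ cells, then
\[
|\la e^{ia(J)}\Sigma e^{F(v)}\ra|\lesssim\|\psi\|\|\psi'\|\,e^{-c|x-x'|}\,e^{C(n+\|v\|^2)}.
\]
The corresponding bound holds without sources.

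\noindent ii) There holds
\begin{equation}\label{eqGamma}
\la e^{ia(J)}\Sigma K\ra=e^{i\kappa\Lk(\bar J)/2}\;\Gamma(J;K),
\end{equation}
where the first two derivatives of $\Gamma$ in $J$, along conserved directions, are bounded with respect to the $L^2$ norm. In particular $\Gamma$ extends continuously to $L^2$ limits of the currents $J$.

\noindent iii) Let $K'_y$ be the translate of $K'$ by $y$. As $y\to\infty$, $\la KK'_y\ra\to\la K\ra\la K'\ra$ at a fixed exponential rate. Also $\Gamma(J;KK'_y)\to\Gamma(J;K)\la K'\ra$, for the limiting currents as well.
\end{Prop}
\begin{Proof}
{\em Polymers.} Call two blocks {\em linked} if
\[
\dist(X,X')\le R+20\min(\diam X,\diam X').
\]
A {\em polymer} $P$ is a set of blocks connected under this relation. Two polymers are {\em compatible} if no block of one is linked to a block of the other. Put
\[
K_P:=\prod_{X\in P}(e^{V_X}-1),\quad w_P:=\prod_{X\in P}w_X,\quad|P|:=\sum_{X\in P}|X|,\quad d_P:=\sum_{X\in P}(3R+21\diam X).
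\]
The {\em halo} $P^+$ is the ball of radius $d_P$ about a point of $P$, or the whole torus if $d_P>\ell/8$. It contains the $2R$-neighbourhood of the convex hull of $P$.

Of two unlinked blocks, the smaller lies in an embedded ball at distance greater than $R$ from the other. By Lemma~\ref{Dom}~$i)$, the $K_P$ of pairwise compatible polymers are therefore independent.

Let $\mu_1:=\mu/200$. For $R$ and then $N$ large, the sum of $w_Xd_X^3e^{3|X|+2\mu_1d_X}$ over the blocks containing a given cell is at most $e^{-\mu R/3}$. Summing over spanning trees, we obtain for any fixed $n$ and every cell $\Delta$
\begin{equation}\label{eqKP}
\sum_{P:\,P^+\cap\Delta\ne\emptyset}w_P\,d_P^{\,n}\,e^{2|P|+\mu_1d_P}\le e^{-\mu R/4}.
\end{equation}

{\em The expansion.} Expand $e^{-ia([x',x])}\Sigma K=\sum_\omega O_\omega$ by~\eqref{eqWalk}, the sum including the integrations. The functional $O_\omega$ is localized in its {\em root}. This is the set of cells which meet the balls of the walk, the sources, the current $[x',x]$ or the support of $K$. A polymer is {\em attached} if its halo meets the root.

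If $P$ is not attached, then $J$ is conserved on the ball $P^+$. By extending a vector potential, we obtain a conserved current $\tilde J$, linear in $J$, which equals $J$ on $P^+$ and is supported in the doubled ball, with $\|\tilde J\|\lesssim\|J\|_{L^2(P^+)}$. By Lemma~\ref{Dom}~$i)$,
\[
z_J(P):=\frac{\la e^{ia(\bar J)}K_P\ra_0}{\la e^{ia(\bar J)}\ra_0}=\frac{\la e^{ia(\tilde J)}K_P\ra_0}{\la e^{ia(\tilde J)}\ra_0}.
\]
By~\eqref{eqChar}, the last denominator has modulus at least $e^{-Cg^2c_*^2}\ge\frac12$. Lemma~\ref{Dom}~$ii)$ and Proposition~\ref{Blocks} now give
\begin{equation}\label{eqAct}
|z_J(P)|\le2w_Pe^{|P|},\qquad|D^2z_J(P)[J',J'']|\lesssim g^2w_Pe^{|P|}d_P^{\,n}\,\|J'\|_{L^2(P^+)}\|J''\|_{L^2(P^+)}
\end{equation}
for some fixed $n$. Further, $z_J(P)$ is even in $J$, because the $V_X$ are even in $a$. So its first derivative obeys the second bound with $J''=J$.

By~\eqref{eqKP}, the theorem of Koteck\'y and Preiss~\cite{KP} applies. It expresses the logarithm of a polymer partition function as an absolutely convergent sum of terms $\phi_J(\calC)$ over clusters $\calC$ of polymers. We sum over the unattached polymers and divide by the partition function. This gives
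\begin{equation}\label{eqExp}
\la e^{ia(J)}\Sigma K\ra_\ell=\sum_\omega\sum_\calP\Big\la e^{ia(\bar J)}O_\omega\prod_{P\in\calP}K_P\Big\ra_0\;\exp\sum_\calC u(\calC).
\end{equation}
Here $\calP$ runs through the compatible sets of attached polymers. We have $u(\calC)=\phi_J(\calC)-\phi_0(\calC)$ if all polymers of $\calC$ are unattached and compatible with $\calP$, and $u(\calC)=-\phi_0(\calC)$ otherwise.

Let $d_\calC$ be the sum of the $d_P$, $P\in\calC$, and let the halo $\calC^+$ be the union of the $P^+$. For the first kind of cluster, \eqref{eqAct} provides the factor $g^2\|J\|^2_{L^2(\calC^+)}$. The halo of a cluster of the second kind meets the root or a member of $\calP$. Therefore
\begin{equation}\label{equ}
\sum_\calC|u(\calC)|\,e^{\mu_1d_\calC}\lesssim g^2\|J\|^2+e^{-\mu R/4}\Big(|{\rm root}|+\sum_{P\in\calP}|P|\Big).
\end{equation}
The Gaussian expectation in~\eqref{eqExp} is bounded by $e^{|{\rm root}|}\|O_\omega\|_{L^2(\EE_*)}\prod w_Pe^{|P|}$. A walk with $r$ steps has weight $\eps^r$, and $r+1\gtrsim|x-x'|$. Hence~\eqref{eqExp} converges absolutely, uniformly in $\ell$, and $i)$ holds.

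{\em Consequences.} On the functionals localized in a fixed ball, $\la\cdot\ra_0$ does not depend on $\ell$ for large $\ell$. The connected blocks in that ball do not depend on $\ell$ either, and the pair blocks converge. So the limit exists term by term, and continuity follows in the same way. Two tori of different position and orientation can be given cells which agree on a ball of radius $\ell/4$. All other ingredients are Euclidean covariant. This proves the invariance.

For $ii)$, extract from each term the factor $\la e^{ia(\bar J)}\ra_0$, given by~\eqref{eqChar}. The remaining quotient depends only on $\bar J$ in a ball containing the root and the halos of $\calP$. Its derivatives are bounded as in~\eqref{eqAct}, at the cost of a power of the radius. The derivatives of $\sum u(\calC)$ are bounded by~\eqref{eqAct}, \eqref{eqKP} and the Schwarz inequality.

For $iii)$, the root has two distant parts. The terms in which the walk, the attached polymers or a cluster touching them extend over a fixed fraction of the distance are exponentially small. All other terms factorize by Lemma~\ref{Dom}~$i)$. In the factor belonging to $K'_y$, the dependence on $J$ disappears as $y\to\infty$, since $J$ is square integrable.
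\end{Proof}

\section{Charged States and their Spin}\label{secSpin}
Let $\theta$ be the reflection of $x_0$. It acts on gauge fields as on one-forms, on functionals by $(\theta K)(a):=\overline{K(\theta a)}$, and on spinors by $(\theta\psi)(x):=-\gamma_0\psi(\theta x)$. Reflection positivity on the torus is proved in Appendix~\ref{appRP}, and it passes to the limit. In particular, the form $\la\theta K'\cdot K\ra$ on the $K$ supported in $x_0\ge0$ defines a Hilbert space $\calH_0$. The constant $1$ defines the vector $\Omega$.

\paragraph{Strings.}
Fix a smooth probability density $j_0$ with compact support in $\{x_0>0\}$. A {\em charged datum} $\Phi=(x,\psi,j,K)$ consists of a source with $x_0>1$, a rotated copy $j$ of $j_0$ supported in $\{x_0>0\}$, and a functional $K$ supported in $x_0\ge0$.

With two data $\Phi',\Phi$ we associate a random line. Draw $u,z,z'$ independently with densities $\rho,j,j'$. The line comes from infinity along $\theta x'+u+\RR_+\theta z'$, runs straight from $\theta x'+u$ to $x+u$, and leaves along $x+u+\RR_+z$. Its mean current is $\bar J=J+[\theta x',x]$. The part $J$ consists of two {\em strings}, which are supported in cones and decay like the inverse square of the distance. We fix $c_*$ such that always $\|J\|\le c_*-1$.

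For two disjoint polygonal lines, the {\em winding angle} is defined as follows. For each pair of segments, take the angle swept by their separation vector at equal times, with the sign given by the two time orientations, and sum over the pairs. This angle is additive over time intervals, and each pair of segments contributes at most $\pi$. For closed lines it is $2\pi$ times the linking number. Let $W(\Phi',\Phi)$ be its expectation for two independent copies of our random line. We define
\begin{equation}\label{eqScalar}
(\Phi',\Phi):=e^{iW(\Phi',\Phi)/N}\;\Gamma(J;\theta K'\cdot K),
\end{equation}
where the sources are $(\theta x',\theta\psi')$ and $(x,\psi)$.

\begin{Lem}\label{Pos}
The kernel~\eqref{eqScalar} is positive semi-definite.
\end{Lem}
\begin{Proof}
We close the line far away. Draw a further point $y$ from a smooth density in the plane $x_0=0$, with compact support not containing the origin. For large $s$, consider the closed polygon with vertices
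\[
\theta x'+u,\quad x+u,\quad sz,\quad sy,\quad s\,\theta z' .
\]
Let $\bar J_s=J_s+[\theta x',x]$ be its mean current. The two far segments give a current of size $O(s^{-2})$ in a ball of radius $O(s)$. The others converge with the majorant $C(1+|\cdot|)^{-2}$. So $J_s\to J$ in $L^2$.

The flux of $J_s$ through $x_0=0$ is the same for all data. By Proposition~\ref{RP}, the kernel $\la e^{ia(J_s)}\Sigma\,\theta K'\cdot K\ra$ is positive semi-definite. By~\eqref{eqGamma} it equals $e^{iW_s/N}\Gamma(J_s;\theta K'\cdot K)$, where $W_s=2\pi\Lk(\bar J_s)$ is the expected winding angle of two such polygons.

Given finitely many data, choose $t$ later than all their sources. The contribution of the times $|x_0|\le t$ to $W_s-W$ tends to zero, since the far segments have bounded slope and recede to infinity. The times $x_0>t$ contribute a real number $c_s(\Phi)$, and the times $x_0<-t$ contribute $-c_s(\Phi')$. Such phases do not affect positivity.
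\end{Proof}
Let $\calH_1$ be the Hilbert space defined by~\eqref{eqScalar}. We call the vectors of $\calH_0$ and $\calH_1$ which come from data supported in $x_0>0$ {\em Euclidean vectors}. They are total.

\begin{Prop}[Fractional Spin.]\label{Spin}
For $q=0,1$, the Euclidean motions continue analytically to a unitary positive energy representation $U_q$ of the universal covering of the Poincar\'e group on $\calH_q$. The representation $U_0$ has a mass gap and a unique vacuum. The mass in $\calH_1$ is bounded away from zero, and
\[
U_1(\tilde r(2\pi))=-e^{-2\pi i/N}.
\]
\end{Prop}
\begin{Proof}
For non-parallel $z,\tilde z$ in the upper half-space, let $\beta(z,\tilde z)$ be the polar angle of the spatial vector $\boldsymbol z/z_0-\tilde{\boldsymbol z}/\tilde z_0$. This is the asymptotic direction of the separation of two half-lines. The winding angle of two copies of our line is therefore congruent to $\beta(z,\tilde z)-\beta(z',\tilde z')$ modulo $2\pi$.

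Let $\sigma$ be a Euclidean motion, reached from the identity by a path along which $j$ stays in the upper half-space. Let $b(\sigma,j)$ be the continuous change of $\beta(z,\tilde z)$ along this path, averaged over $z,\tilde z$ with density $j$. Then
\[
b(\sigma\sigma',j)=b(\sigma,\sigma'j)+b(\sigma',j).
\]
If we move both lines rigidly by $\sigma$, the data become $\sigma\Phi$ and $\theta\sigma\theta\,\Phi'$. The winding angle changes continuously, and thus by exactly the change of the asymptotic angles:
\[
W(\theta\sigma\theta\,\Phi',\sigma\Phi)=W(\Phi',\Phi)+b(\sigma,j)-b(\theta\sigma\theta,j').
\]
The function $\Gamma$ is invariant, because both other factors in~\eqref{eqGamma} are. Hence
\[
\sigma\cdot\Phi:=e^{-ib(\sigma,j)/N}\,\sigma\Phi
\]
is a continuous local action on the Euclidean vectors, and it satisfies $(\theta\sigma\theta\cdot\Phi',\sigma\cdot\Phi)=(\Phi',\Phi)$. The motions of the plane $x_0=0$ act globally and unitarily. For the rotation by $2\pi$ we have $b=2\pi$, and the spinor changes sign. This rotation therefore acts as $-e^{-2\pi i/N}$.

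The continuation follows the scheme of~\cite{FOS}. Smear the Euclidean vectors over small neighbourhoods of the identity. This gives a dense domain invariant under the Lie algebra. On it the generators which are even under $\theta$ are skew-symmetric, and the odd ones are symmetric. Multiplying the latter by $i$, we obtain a representation of the Poincar\'e algebra.

For an odd generator $X$, the positive semi-definite kernel $(e^{sX}\cdot\Phi,e^{s'X}\cdot\Phi)$ depends only on $s+s'$. By Widder's theorem it is a Laplace transform. So all vectors of the domain are analytic for the Hamiltonian and the two boosts, which generate the Lie algebra. By J.~Simon's criterion~\cite{JSimon}, a skew-symmetric representation on an invariant domain of analytic vectors for a set of Lie generators is integrable. This gives $U_1$, and $U_0$ is obtained in the same way.

By Proposition~\ref{Limit}~$i)$, $(\Phi,e^{-tH}\Phi)=O(e^{-ct})$ in $\calH_1$. So $H\ge c$, and by Lorentz invariance the mass is at least $c$. The statements on $U_0$ follow from Proposition~\ref{Limit}~$iii)$.
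\end{Proof}

\section{The Single Particle Space}\label{secShell}
Put $\nu:=\mu_1/800$. Note that $\nu$ does not depend on $R$ or $N$.

\begin{Prop}\label{Shell}
For $R$ and then $N$ large, the mass spectrum of $U_1$ below $1+\nu/2$ is a non-empty finite set of eigenvalues of finite multiplicity.
\end{Prop}
\begin{Proof}
Let $\Phi_v$ be the translate of $\Phi$ by $v=(t,\boldsymbol v)\in(L\II)^3$, $t\ge0$. We shall cut the expansion of $(\Phi',\Phi_v)$ into irreducible pieces which decay faster than $e^{-(1+\nu)t}$.

{\em Step 1: A walk with almost sharp decay.} Use~\eqref{eqWalk} for $\Sigma$, with $L$ replaced by $L_1:=100R$ and $\rho_y$ replaced by the indicator $1_y$ of the unit cube about $y\in\II^3$. The cells and blocks remain unchanged. A step is represented by the operator
\[
T(y',y):=e^{-ia([y',y])}\,e^{i\varphi_{y'}}1_{y'}T_y\,e^{-i\varphi_y}
\]
between the $L^2$ spaces of two unit cubes. It is gauge invariant and localized in $B(y,L_1+4)$. Its norm is at most $\eps_1:=CL_1e^{-L_1}$, by~\eqref{eqCT}. The two end factors are treated likewise, and are localized in balls of radius $3L_1$ about the sources. The extracted phases combine with the strings into $e^{ia(\hat J)}$. Here $\hat J$ is the mean current of our random line, with its middle segment replaced by the walk. We orient the walk from the lower source to the upper one.

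Write $T=T^0+T'$, where $T^0$ is the value at $a=0$, a compact operator. Call a step {\em marked} if it carries $T'$. By Lemma~\ref{Local}~$ii)$ and the embedding $H^{1/4}\subset L^{12/5}$,
\[
\|T'(a+gh)\|\le2\eps_1\min\big(1,\,C_R\,g\,(Z(a)+\|\nabla h\|_{L^2(B(y,L_1+4))})\big),\qquad\EE_*Z\le1 .
\]
Let $n_0$ be the size of a maximal disjoint family of marked balls. By~\eqref{eqTal}, the product of the minima has $L^4$ norm at most $(C_Rg)^{n_0}$. The marked balls meet at most $C_Rn_0$ cells.

We now repeat the expansion~\eqref{eqExp}, with $\hat J$ in place of $\bar J$. The root consists of the cells which meet the thickened walk, the marked balls, the end balls or the supports of $K$ and $\theta K'$. Unmarked steps depend on $a$ only through $e^{ia(\hat J)}$, so they do not count in the factor $e^{|X|}$ of~\eqref{eqDom}. Finally we expand $\exp\sum u(\calC)=\prod(1+(e^{u(\calC)}-1))$.

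A {\em configuration} consists of a walk with $r$ steps, its marks, a set $\calP$ and a set of clusters. Its weight is bounded by
\begin{equation}\label{eqWeight}
C_{\Phi,\Phi',R}\,(2\eps_1)^r(C_Rg)^{n_0}\prod_Pw_Pe^{|P|}\prod_\calC|e^{u(\calC)}-1| .
\end{equation}
An unmarked step meets $O(R)$ cells. By~\eqref{eqKP} and~\eqref{equ}, the sum over polymers and clusters costs at most a constant times $e^rC_R^{n_0}$. This remains true with the additional weight $e^{\mu_1d}$, where $d$ is the sum of all $d_P$ and $d_\calC$ in the configuration. There are $O(L_1^3)$ choices for a step, so the expansion converges absolutely.

To justify it in infinite volume, stop the new walk after $r$ steps and expand the remaining propagator as in Section~\ref{secVol}. By the same bounds the remainder tends to zero as $r\to\infty$. The limit $s\to\infty$ of Lemma~\ref{Pos} is taken term by term. It replaces $\la e^{ia(\hat J)}\ra_0$ by
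\begin{equation}\label{eqLine}
\exp\big(i\hat W/N-\tfrac12g^2\la\hat J,f_0(\curl)\hat J\ra\big),
\end{equation}
where $\hat W$ is the expected winding angle of the modified line.

{\em Step 2: Cuts.} A step is {\em long} if it advances in time by at least $L_1/2$, and {\em short} otherwise. The {\em slab} of a long step is the set of points whose time lies in the middle third of its time interval. A long step is {\em clean} if no other thickened step meets its slab. It is a {\em cut} if, in addition, its slab meets no marked ball, end ball, string or halo, nor the support of $K$ or $\theta K'$.

The cuts divide a configuration into {\em pieces}, and the weight factorizes over them. Indeed, $\hat W$ is additive in time. The other term in~\eqref{eqLine} has range $R$, much less than the width of a slab. The remaining Gaussian expectation factorizes by Lemma~\ref{Dom}~$i)$, and each factor depends only on $\hat J$ between the adjacent slabs and within them. Attachment, compatibility and the numbers $u(\calC)$ are determined inside the halos. The operators $T$ are multiplied in the order of the walk. Thus each piece yields an operator depending only on that piece and on its adjacent cuts. We count each cut as part of the piece below it.

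{\em Step 3: Decay of a piece.} Let a piece have $r$ steps, of which $r_s$ are short and $r_c$ are clean. Let $\tau$ be its advance in time.

If a later step meets the slab of a long step, then some run of steps starting right after the long one has negative total advance. More than a quarter of that run is short. Selecting disjoint runs greedily, we see that there are at most $4r_s$ such long steps. The same holds with earlier steps. Therefore $r-r_c\le9r_s$, and
\[
\tau\le(L_1+2)r-\tfrac12L_1r_s\le(L_1+2)r-4\nu L_1(r-r_c).
\]
The slabs of clean steps are disjoint, and have width at least $L_1/6$. All but one of them are met by one of the objects in the definition of a cut. A halo of size $d'\ge3R$ meets at most $100d'/L_1$ slabs, and the marked balls meet at most $Cn_0$. The end balls, the strings, $K$ and $K'$ meet a bounded number, since the walk crosses a clean slab only once. Hence
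\[
L_1r_c\le100d+CL_1n_0+C_{\Phi,\Phi',R}.
\]
By the choice of $\nu$, these two inequalities give
\[
(1+\nu)\tau\le(1-3\nu)L_1r+4r+\mu_1d+C_Rn_0+C_{\Phi,\Phi',R}.
\]
We combine this with~\eqref{eqWeight}. After multiplication by $e^{(1+\nu)\tau}$, each step contributes at most $CL_1^4e^{-3\nu L_1}$, which is small for large $R$. The factor $(C_Rg)^{n_0}$ is at most one for large $N$. So the norms of the pieces are summable with the weight $e^{(1+\nu)\tau}$.

{\em Step 4: The renewal equation.} Modulo $(L\II)^3$ there are finitely many possible cuts. For $\Re E$ sufficiently negative, summing the geometric series gives, up to an entire function of $E$,
\begin{equation}\label{eqRenew}
\sum_ve^{Et-i\boldsymbol p\cdot\boldsymbol v}(\Phi',\Phi_v)=k_{\Phi',\Phi}(E,\boldsymbol p)+A_{\Phi'}(E,\boldsymbol p)\big(1-\mathcal K(E,\boldsymbol p)\big)^{-1}B_\Phi(E,\boldsymbol p).
\end{equation}
Here $k$ collects the configurations without cuts, $A$ and $B$ the end pieces, and $\mathcal K$ the pieces between two cuts. By Step 3 all four are analytic for $\Re E<1+\nu$. The operator $\mathcal K$ acts on finitely many copies of the $L^2$ space of a cube, and does not depend on $\Phi,\Phi'$. It is compact, since every piece contains the factor $T^0$ of a cut. It tends to zero as $\Re E\to-\infty$. By the analytic Fredholm theorem, $(1-\mathcal K)^{-1}$ is meromorphic for $\Re E<1+\nu$, with principal parts of finite rank.

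Decompose $\calH_1$ as a direct integral over the spatial momentum $\boldsymbol p$ modulo the dual lattice. By Lorentz invariance the measure is equivalent to Lebesgue measure. For almost every $\boldsymbol p$, the left hand side of~\eqref{eqRenew} is a multiple of the matrix element of $(1-e^{L(E-H)})^{-1}$ in the fibre, and a countable set of Euclidean vectors is total in that fibre. Choose such a $\boldsymbol p$ near zero. In its fibre, the spectrum of $H$ below $1+\nu$ is then discrete and of finite multiplicity. The fibre contains the whole multiplicity space of $U_1$, on which $H=(m^2+\boldsymbol p^2)^{1/2}$. This proves the assertion, except that the set might be empty.

{\em Step 5: Non-emptiness.} Take $K=1$ and let $N\to\infty$ with $R$ fixed. In~\eqref{eqExp} we may then replace $O_\omega(a)$ by $O_\omega(0)$ and the current by zero. The error vanishes term by term, and the series is dominated. Hence $(\Phi,e^{-tH}\Phi)$ converges to the two-point function of the free Dirac field of mass one. For suitable $\psi$ and large fixed $t$, the ratio of the values of that function at $t+1$ and $t$ exceeds $e^{-1-\nu/4}$. So $\inf\operatorname{spec}H<1+\nu/2$ for large $N$.
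\end{Proof}

\section{The Observables and the Anyon Sector}\label{secObs}
\paragraph{The Field Strength.}
The following construction applies to $\calH_0$ and $\calH_1$ alike.

\begin{Prop}\label{Field}
The Euclidean field $F$ continues to a hermitian covariant vector field $\mathsf F$ on $C^\infty(H)$. For real test functions $f$, the operators $\mathsf F(f)$ are essentially self-adjoint on every core of $H$. Their closures commute strongly if the supports are causally separated.
\end{Prop}
\begin{Proof}
{\em Energy bounds.} Let $u\in L^2(\RR^2,\CC^3)$ be supported in the unit disc, with $\|u\|\le1$. Let $A_t(u)$ translate a datum by the time $t$ and then multiply it by $\exp F(1_{[0,t]}\otimes u)$. Its formal adjoint is $A_t(u^\theta)$, where $u^\theta:=(\bar u_0,-\bar u_1,-\bar u_2)$. By Proposition~\ref{Limit}~$i)$, a product of $n$ such operators has expectation at most $C_\Phi e^{Cnt}$. The iterated Schwarz inequality then gives $\|A_t(u)\|\le e^{Ct}$.

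Let $X_t(u)$ be the derivative of $A_t(zu)$ at $z=0$. The Borel-Carath\'eodory inequality on $|z|\le1$ yields, for $t\le1$,
\[
|(\Psi,X_t(u)\Psi)|\le2\big(e^{Ct}\|\Psi\|^2-(\Psi,e^{-tH}\Psi)\big)\lesssim t\,(\Psi,(H+1)\Psi).
\]
Let the form $F(u)$ be a weak limit point of $X_t(u)/t$ as $t\to0$. The identity $X_{t+s}=X_te^{-sH}+e^{-tH}X_s$ shows that
\begin{equation}\label{eqX}
X_t(u)=\int_0^te^{-sH}F(u)e^{-(t-s)H}ds .
\end{equation}
So $F(u)$ is unique, and it is bounded by $C(H+1)$ as a form. By translations it extends to all Schwartz functions $u$. The spectrum condition shows that $F(0)$ exists as a form bounded by a power of $H+1$.

The forms $F_0,iF_1,iF_2$ are symmetric. Translating them in real time and smearing, we obtain $\mathsf F(f)$. This form and all its multiple commutators with $H$ are bounded by multiples of $H+1$. The commutator theorem~\cite[Section~19.4]{GJ}, \cite{DF} states that such forms define operators preserving $C^\infty(H)$ which are essentially self-adjoint on every core of $H$. It also states that two of them commute strongly if they commute on $C^\infty(H)$.

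{\em Covariance.} Let $\sigma_s$ be the rotation by a small angle $s$ in the $(x_0,x_1)$ plane. For Euclidean vectors,
\[
(\sigma_{-s}\cdot\Phi',F(0)\,\sigma_s\cdot\Phi)=\sigma_s\,(\Phi',F(0)\Phi).
\]
Such vectors are of the form $e^{-\delta H}\Phi_0$ with $\Phi_0$ Euclidean. So $\sigma_s\cdot\Phi$ is analytic near the imaginary $s$-axis, in the graph norm of every power of $H$. For imaginary $s$ the identity is the covariance of $\mathsf F$ under boosts. It extends to $C^\infty(H)$, since the Euclidean vectors span a core for all powers of $H$.

{\em Locality.} Let $F(z)$ be the translate of $F(0)$ by a complex Euclidean vector $z$. The function $(\Phi',F(z)F(z')\Phi)$ is analytic where
\[
\Re(z_0'-z_0)>|\Im(\boldsymbol z'-\boldsymbol z)|
\]
and $\Re z_0,\Re z'_0,\Im\boldsymbol z,\Im\boldsymbol z'$ are small. At real points it is the Euclidean correlation function. Its boundary values at imaginary times are the Minkowski products.

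Euclidean covariance under $\sigma_s$ extends it to the points which $\sigma_s$ maps into this domain. For small $s$ of the appropriate sign, these include a neighbourhood of any Minkowski point with $z'-z=(it,y_1,y_2)$ and $y_1>|t|$. The product in the opposite order extends to the same points, using the opposite sign of $s$. Near the real points with $z_0=z_0'=0$, both extensions equal the Euclidean correlation function. Being real analytic, they agree on the connected set $y_1>|t|$. Covariance gives commutativity at all space-like separations.
\end{Proof}
We replace $\calH_0$ by the closure of the field polynomials applied to $\Omega$. These vectors form a core for $H$ on that space. Let $\mathfrak A(\calO)$ be the $C^*$-algebra on $\calH_0\oplus\calH_1$ generated by the operators $(\mathsf F(f)\pm i)^{-1}$, with $f$ supported in $\calO$. This is a local covariant net. We denote its translations by $\alpha_x$, its two representations by $\pi_0$ and $\pi_1$, and the vacuum state by $\omega_0$. By Propositions~\ref{Spin} and~\ref{Field}, $\calA(\calO):=\pi_0(\mathfrak A(\calO))''$ is a massive local theory.

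\begin{Lem}\label{Cluster}
For $A\in\mathfrak A$, $\pi_1(\alpha_{\boldsymbol x}(A))$ converges weakly to $\omega_0(A)1$ as $\boldsymbol x$ tends to spatial infinity.
\end{Lem}
\begin{Proof}
Consider $(\Phi',F(z_1+\boldsymbol x)\cdots F(z_n+\boldsymbol x)\Phi)$. These analytic functions are bounded uniformly in $\boldsymbol x$, with polynomial growth at the boundary of their domain. By Proposition~\ref{Limit}~$iii)$, they converge at Euclidean points to $(\Phi',\Phi)$ times the vacuum function. By Vitali's theorem the boundary values converge as well. So the assertion holds for field polynomials, between Euclidean vectors.

Given a field polynomial $B$ and $\delta>0$, essential self-adjointness provides a polynomial $B'$ with $\|((\mathsf F(f)\pm i)B'-B)\Omega\|<\delta$. Then
\[
\limsup_{\boldsymbol x\to\infty}\big\|\alpha_{\boldsymbol x}\big((\mathsf F(f)\pm i)^{-1}B-B'\big)\Phi\big\|\le\delta\|\Phi\| ,
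\]
and the same bound holds on $\Omega$. By induction, the assertion holds for products of resolvents.
\end{Proof}

\paragraph{Magnetic Flux.}
We must exclude that the charged particle is invisible to the observables. Choose $u_n\in C_0^\infty(\RR^2)$ equal to one on the disc of radius $n$, with $\|\nabla u_n\|_{L^2}\to0$. This is possible in two dimensions. Let $B_n:=X_1((u_n,0,0))$, the magnetic flux smeared over a unit Euclidean time interval.

\begin{Lem}\label{Flux}
For Euclidean vectors $\Phi\in\calH_q$, $B_n\Phi$ converges in norm to $q\kappa\,e^{-H}\Phi$. Consequently $\pi_1$ does not contain $\pi_0$.
\end{Lem}
\begin{Proof}
Let $v_n:=1_{[0,1]}\otimes(u_n,0,0)$ and $v'_n:=1_{[-1,0]}\otimes(u_n,0,0)$. Their curls $J_n,J'_n$ have no time component and tend to zero in $L^2$. Inserting $\exp iF(tv_n+t'v_n')$ between $e^{-H}\Phi'$ and $e^{-H}\Phi$ amounts to adding $tJ_n+t'J'_n$ to the current.

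Let $q=1$. For large $n$, and then large $s$, the polygon of Lemma~\ref{Pos} passes once through the region where $v_n$ or $v_n'$ is non-zero, and $u_n=1$ along it. So $\Lk$ increases by $2(t+t')$. By~\eqref{eqGamma}, the scalar product acquires the factor $e^{i\kappa(t+t')}$. The first two derivatives of $\Gamma$ in $t,t'$ tend to zero, by Proposition~\ref{Limit}~$ii)$. Differentiating at $t=t'=0$ gives the convergence of $(\Phi',e^{-H}B_n\Phi)$ and of $\|B_n\Phi\|^2$ to the asserted values. For $q=0$ the argument is the same, without the line.

Suppose that $\pi_1$ contains $\pi_0$. The isotypic subspace is then invariant under translations. It has the form $\calH_0\otimes\mathcal V$, with the observables acting on the first factor and $H=H_0\otimes1+1\otimes H'$, $H'\ge0$. For $\xi\in\mathcal V$, Eq.~\eqref{eqX} gives
\[
B_n^*(\Omega\otimes\xi)=B_n\Omega\otimes e^{-H'}\xi\;\to\;0 .
\]
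Hence $\kappa\,(\Omega\otimes\xi,e^{-H}\Phi)=0$ for all Euclidean $\Phi\in\calH_1$, and $\xi=0$.
\end{Proof}

\paragraph{Proof of Theorem~\ref{Main}.}
We use two general theorems.

(B) In a positive energy representation of a local net, the translations have a canonical minimal implementation $V$ inside the von Neumann algebra generated by the observables. Its spectrum is Lorentz invariant in every sub-representation~\cite{BB,Bor}.

(BF) An irreducible positive energy representation whose spectrum begins with an isolated shell of positive mass is equivalent to a vacuum representation on the causal complement of every space-like cone~\cite{BuF}. The vacuum state is the limit of space-like translates. For the statement in three dimensions see also~\cite[Section~2]{FGR}.

Let $m$ be the lowest mass in $\calH_1$. By Proposition~\ref{Shell} it is isolated, and its eigenspace is $\calH^{(1)}\cong L^2(H_m)\otimes\CC^n$. Let $\calM:=\pi_1(\mathfrak A)''$, and let $\calH'$ be the closure of $\calM\calH^{(1)}$. This space is invariant under $U_1$.

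We first show that the translations on $\calH'$ coincide with $V$. Write $U_1(x)=V(x)V'(x)$ with $V'(x)\in\calM'$. Applying (B) to the spectral subspaces of $V'$, we see that the joint spectrum of $V,V'$ is invariant under $(p,p')\mapsto(\Lambda p,p')$ for all Lorentz transformations $\Lambda$. Suppose that $p+p'\in H_m$. Since $H_m$ is isolated and the Lorentz group is connected, $\Lambda p+p'\in H_m$ for all $\Lambda$. Thus $\Lambda p\cdot p'$ is constant, and $p=0$ or $p'=0$. A $V$-invariant unit vector would induce the state $\omega_0$ by Lemma~\ref{Cluster}, and Lemma~\ref{Flux} excludes this. So $V'=1$ on $\calH^{(1)}$, and hence on $\calH'$.

Next we show that the commutant $\mathcal N$ of $\calM$ on $\calH'$ is finite-dimensional. It commutes with the translations and acts faithfully on $\calH^{(1)}$. So its elements are given by $n\times n$ matrix functions $c(p)$ on $H_m$. Smearing over the Lorentz group shows that those with continuous $c(p)$ are weakly dense. Suppose that such a $c\ne0$ vanishes at a point $p_*$. For small $\delta$, the spectral projection of $c^*c$ for $(\delta,\infty)$ defines a sub-representation whose spectrum meets $H_m$ but omits a neighbourhood of $p_*$. This contradicts (B). So evaluation at $p_*$ is injective, and $\dim\mathcal N\le n^2$.

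The Poincar\'e group acts on $\mathcal N$ by automorphisms. It acts trivially, because its covering has no non-trivial finite-dimensional unitary representations. A minimal projection of $\mathcal N$ therefore defines an irreducible covariant sub-representation $\pi$ of $\pi_1$, which contains vectors of mass $m$. Property $i)$ follows from Proposition~\ref{Shell}, and $iii)$ from Proposition~\ref{Spin}. Theorem (BF) applies to $\pi$, and by Lemma~\ref{Cluster} its vacuum representation is $\pi_0$. In particular $\pi$ extends normally to each $\calA(\calO)$, and $ii)$ holds.\hspace*{\fill}$\square$

\appendix
\section{The Dirac Operator in a Rough Field}\label{appRough}
We prove the bound~\eqref{eqRough} and the probabilistic statements used in Lemma~\ref{Local}. Let $P_j$ be real even Littlewood-Paley blocks. For $M=2^n$ we merge the blocks with $j\le n$ into one, again called $P_n$, and write $S:=S_{0,M}$. We identify a field $b$ with the matrix $-i\gamma\cdot b$, and put
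\[
b^\uparrow:=\sum_{j\ge k}P_jbP_k,\qquad b^\downarrow:=b-b^\uparrow,\qquad\mathbb B_{jk}:=P_j\,b\,P_{>j}SP_{\ge k}\,b\,P_k .
\]
Then $b^\downarrow Sb^\uparrow=\sum\mathbb B_{jk}$. Let $[\![b]\!]$ be the least number $\xi$ such that, for all $0\le n\le j,k$,
\[
\|P_{\le j}b\|_{L^\infty}\le\xi\,2^{5j/8},\qquad\|\mathbb B_{jk}\|\le\xi^2\,2^{(j+k)/8}.
\]

\begin{Lem}
The bound~\eqref{eqRough} holds. Under its conditions the resolvent is a convergent power series in $b^\uparrow$, $b^\downarrow$, $b^\downarrow Sb^\uparrow$ and $c$.
\end{Lem}
\begin{Proof}
Write $\Lambda:=\Lambda_M$. Summing over the blocks gives
\[
\|\Lambda^{-3/4}b^\uparrow\Lambda^{-1/4}\|+\|\Lambda^{-1/4}b^\downarrow\Lambda^{-3/4}\|\lesssim\xi M^{-3/8},\qquad\|\Lambda^{-1/4}b^\downarrow Sb^\uparrow\Lambda^{-1/4}\|\lesssim\xi^2M^{-1/4}.
\]
The equation $u=Sf+Sbu$ is equivalent to the system
\[
u=v+Sb^\uparrow u,\qquad v=Sf+Sb^\downarrow v+S(b^\downarrow Sb^\uparrow)u .
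\]
Use the norms $\|\Lambda^{1/4}u\|$ and $M^{-1/2}\|\Lambda^{3/4}v\|$. Since $\Lambda S$ is unitary, the system is solved by iteration when $\xi M^{-3/8}$ is small. This gives~\eqref{eqRough} for $c=0$. The embedding $H^{1/4}\subset L^{12/5}$ implies $\|\Lambda^{-1/4}c\Lambda^{-1/4}\|\lesssim\|c\|_{L^6}$. So $c$ is added by a Neumann series.
\end{Proof}

\begin{Lem}
For admissible $a$ and $b=\zeta_ya$, there holds $\|[\![b]\!]\|_{L^q}\le C_qg$. Along convergent sequences of admissible fields, the $P_{\le j}b$ and $\mathbb B_{jk}$ converge in $L^q$, in the weighted supremum norms which define $[\![b]\!]$.
\end{Lem}
\begin{Proof}
The covariance of $b$ is bounded by $Cg^2(1-\Delta)^{-1}$. By Bernstein's inequality, $\|P_{\le l}b\|_{L^\infty}$ has $L^q$ norm $\lesssim g2^{(1/2+\beta)l}$ for every $\beta>0$.

Insert $P_l$ next to $S$ in $\mathbb B_{jk}$. Only $l\ge\max(j,k)-1$ contributes, and only the frequencies of $b$ up to $2^{l+5}$ matter. So the $l$-th term has $L^q$ norm $\lesssim g^22^{2\beta l}$. We claim that it is also
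\begin{equation}\label{eqSecond}
\lesssim g^2\,2^{C(j+k)}\,2^{-l}
\end{equation}
for some constant $C$. Let $S_l(p)$ be the multiplier between the two fields. It is supported where $|p|\lesssim2^l$, is of size $2^{-l}$, and has gradient $O(2^{-2l})$. Consider the matrix element of $bS_lb$ between smooth test spinors.

Its mean is given by the multiplier which results from convolving $S_l$ with the spectral measure of $a$. That measure is even, and has mass $\lesssim g^22^l$ on the ball of radius $2^l$. At $p=0$ the odd part of $S_l$ therefore cancels, and the even part is $O(M2^{-2l})$. With the gradient bound, the multiplier is at most $Cg^2(M+|p|)^22^{-l}$.

Its standard deviation is bounded by $g^2$ times the Hilbert-Schmidt norm of a localization of $(1-\Delta)^{-1/2}S_l(1-\Delta)^{-1/2}$. This norm is $O(2^{-3l/2})$, times smooth norms of the test spinors.

Summing over a Fourier basis of a cube containing the support of $\zeta_y$ costs a power of $2^{j+k}$. This proves~\eqref{eqSecond} in $L^2$, and by Gaussian hypercontractivity in $L^q$. A geometric mean of the two bounds, with $\beta$ small, gives $g^22^{(j+k)/16}2^{-cl}$. With the weight $2^{-(j+k)/8}$ this is summable over $n,j,k,l$. Each term converges with the multipliers, so convergence follows by domination.
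\end{Proof}

\section{Reflection Positivity}\label{appRP}
\begin{Prop}\label{RP}
Consider finitely many sources $(x_i,\psi_i)$, functionals $K_i$ and currents $J_i\in L^2$, all supported in $0\le x_0<\ell/2$. Let $\Sigma_{ik}$ belong to the sources $(\theta x_i,\theta\psi_i)$ and $(x_k,\psi_k)$. Suppose that the functionals
\[
\theta\big(K_ie^{ia(J_i)}\big)\;K_ke^{ia(J_k)}\;\Sigma_{ik}
\]
are gauge invariant. Then their expectations $\la\cdot\ra_\ell$ form a positive semi-definite matrix. The same holds without sources.
\end{Prop}
\begin{Proof}
By Sections~\ref{secDet} and~\ref{secGauss}, it suffices to treat the model with finitely many spatial Fourier modes of $a$, and no cutoff in time.

{\em The Maxwell measure.} For a non-zero spatial momentum, the gauge invariant variables are the transverse component and the longitudinal electric field. The first is a periodic Ornstein-Uhlenbeck process, and the second is an independent white noise in time. On each half of the time circle choose the gauge in which $a_0$ is a multiple of a fixed bump function, and the longitudinal component vanishes at both ends. For momentum zero, the spatial components form a Brownian loop with uniform base point. The temporal holonomy is a uniform angle, which we write as a sum of two independent ones, one for each half.

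In this gauge $a$ is continuous. Given its values at the times $0$ and $\ell/2$, its upper half $a_+$ and its reflected lower half $a'_+$ are independent and identically distributed. We must show that $\Det(a)^N\Sigma$ is a positive kernel in $(a'_+,\psi')$ and $(a_+,\psi)$.

{\em Fermions with a cutoff.} Replace $\gamma\cdot a$ by $\chi_n\gamma\cdot a\chi_n$, where $\chi_n$ is a smooth radial cutoff of the spatial momentum at scale $n$. On a finite-dimensional space of spatial modes, the Dirac operator then has the form $\gamma_0(\partial_0+i\chi_na_0\chi_n+h(t))$, with $h(t)$ self-adjoint. The other modes are free. Let $Y$ and $Y'$ be the evolution matrices from time $0$ to $\ell/2$ in the fields $a_+$ and $a'_+$. The evolution over the lower half is $Y'^*$.

The Hilbert-Schmidt regularized determinant is a positive multiple of $\det(1+YY'^*)$, times the exponential of a linear functional. This exponential has the form $\overline{e^{l(a'_+)}}e^{l(a_+)}$. The propagator is $\Sigma=(v',(1+YY'^*)^{-1}v)$, where $v$ is the dressed spinor, multiplied by $\gamma_0$ and evolved to time $\ell/2$. Let $\hat Y$ be the second quantization of $Y$, and let $c^*$ be the creation operator. On the fermionic Fock space,
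\[
\det(1+YY'^*)=\Tr\hat Y'^*\hat Y,\qquad\det(1+YY'^*)\,\Sigma=\Tr\big(c^*(v')\hat Y'\big)^*c^*(v)\hat Y .
\]
Both are positive kernels, and so are products of them. The subtraction of the infinite volume polarization at zero momentum is a real diagonal term $\sum_\mu c_\mu\int a_\mu^2$. It splits over the two halves and preserves positivity.

{\em Removal of the cutoff.} First restrict $a_+$ and $a'_+$ to a ball in the supremum norm, which also preserves positivity. The operator $S_{0,1}$ is in the Schatten class of order four. So ${\det}_4$ and $\Sigma$ converge boundedly as $n\to\infty$. The cubic trace vanishes by charge conjugation.

It remains to treat the subtracted polarization $\Pi_n(p)$. Route the momenta as $q\pm p/2$. The part of the integrand which is odd in $p$ is then absolutely summable. The even part is absolutely summable after the subtraction, and the terms with derivatives of $\chi_n$ are $O(1/n)$. With Poisson summation, this gives $\Pi_n(p)\to\Pi^\ell(p)$. It also gives $|\Pi_n(p)|\le C(1+|p|)$ for our finitely many spatial momenta.

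The covariance of $a$ is bounded by a multiple of $(1-\partial_0^2)^{-1}$. So the forms $\Pi_n$ converge in Hilbert-Schmidt norm relative to it, and $\la a,\Pi_na\ra$ minus its mean converges in $L^2$. On the ball, the corresponding exponentials are bounded in $L^2$. Indeed, the low frequencies give a bounded contribution, and the high frequencies have small relative operator norm. So positivity survives the limit $n\to\infty$.

Mollifying $a$ in time, and using the gauge invariance of~\eqref{eqLogDet}, identifies the limit with the weight of Section~\ref{secDet} up to a constant. That weight is integrable, so the restriction to the ball can be removed. The constant cancels in~\eqref{eqTorus}.
\end{Proof}

\begin{thebibliography}{99}
\bibitem{AC} R.~Allez and K.~Chouk, \emph{The continuous Anderson hamiltonian in dimension two}, arXiv:1511.02718.
\bibitem{Bal} T.~Balaban, \emph{Regularity and decay of lattice Green's functions}, Commun. Math. Phys. \textbf{89} (1983), 571--597.
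\bibitem{BG} N.~Barashkov and M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. \textbf{169} (2020), 3339--3415.
\bibitem{BoGo} S.G.~Bobkov and F.~G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. \textbf{163} (1999), 1--28.
\bibitem{Bor} H.J.~Borchers, \emph{Locality and covariance of the spectrum}, Fizika \textbf{17} (1985), 289--304; \emph{Translation group and particle representations in quantum field theory}, Lecture Notes in Physics m40, Springer, 1996.
\bibitem{BB} H.J.~Borchers and D.~Buchholz, \emph{The energy-momentum spectrum in local field theories with broken Lorentz-symmetry}, Commun. Math. Phys. \textbf{97} (1985), 169--185.
\bibitem{BrFr} J.~Bricmont and J.~Fr\"ohlich, \emph{Statistical mechanical methods in particle structure analysis of lattice field theories II}, Commun. Math. Phys. \textbf{98} (1985), 553--578.
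\bibitem{BrosMund} J.~Bros and J.~Mund, \emph{Braid group statistics implies scattering in three-dimensional local quantum physics}, Commun. Math. Phys. \textbf{315} (2012), 465--488.
\bibitem{BuF} D.~Buchholz and K.~Fredenhagen, \emph{Locality and the structure of particle states}, Commun. Math. Phys. \textbf{84} (1982), 1--54.
\bibitem{CH} S.~Coleman and B.~Hill, \emph{No more corrections to the topological mass term in QED$_3$}, Phys. Lett. B \textbf{159} (1985), 184--188.
\bibitem{DJT} S.~Deser, R.~Jackiw, and S.~Templeton, \emph{Topologically massive gauge theories}, Ann. Phys. \textbf{140} (1982), 372--411.
\bibitem{Dim} J.~Dimock, \emph{Ultraviolet stability for QED in $d=3$}, arXiv:2009.01156.
\bibitem{DF} W.~Driessler and J.~Fr\"ohlich, \emph{The reconstruction of local observable algebras from the Euclidean Green's functions of relativistic quantum field theory}, Ann. Inst. H. Poincar\'e A \textbf{27} (1977), 221--236.
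\bibitem{FGR} K.~Fredenhagen, M.~Gaberdiel, and S.M.~R\"uger, \emph{Scattering states of plektons (particles with braid group statistics) in 2+1 dimensional quantum field theory}, Commun. Math. Phys. \textbf{175} (1996), 319.
\bibitem{FRS} K.~Fredenhagen, K.-H.~Rehren, and B.~Schroer, \emph{Superselection sectors with braid group statistics and exchange algebras II}, Rev. Math. Phys. \textbf{SI1} (1992), 113--157.
\bibitem{FM1} J.~Fr\"ohlich and P.A.~Marchetti, \emph{Quantum field theories of vortices and anyons}, Commun. Math. Phys. \textbf{121} (1989), 177--223.
\bibitem{FM2} J.~Fr\"ohlich and P.A.~Marchetti, \emph{Spin-statistics theorem and scattering in planar quantum field theories with braid statistics}, Nucl. Phys. B \textbf{356} (1991), 533--573.
\bibitem{FOS} J.~Fr\"ohlich, K.~Osterwalder, and E.~Seiler, \emph{On virtual representations of symmetric spaces and their analytic continuation}, Ann. Math. \textbf{118} (1983), 461--489.
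\bibitem{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum physics}, second ed., Springer, 1987.
\bibitem{GIP} M.~Gubinelli, P.~Imkeller, and N.~Perkowski, \emph{Paracontrolled distributions and singular PDEs}, Forum Math. Pi \textbf{3} (2015), e6.
\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Commun. Math. Phys. \textbf{103} (1986), 491--498.
\bibitem{LM} J.M.~Leinaas and J.~Myrheim, \emph{On the theory of identical particles}, Nuovo Cim. B \textbf{37} (1977), 1--23.
\bibitem{Longo} R.~Longo, \emph{On the spin-statistics relation for topological charges}, Operator Algebras and Quantum Field Theory (Rome, 1996), International Press, 1997.
\bibitem{Lue} M.~L\"uscher, \emph{Bosonization in 2+1 dimensions}, Nucl. Phys. B \textbf{326} (1989), 557--582.
\bibitem{Mar} P.A.~Marchetti, \emph{Introduction to abelian anyons in planar systems}, arXiv:2507.03597.
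\bibitem{MuNoGo} J.~Mund, \emph{No-go theorem for ``free'' relativistic anyons in $d=2+1$}, arXiv:hep-th/9712119.
\bibitem{MuSS} J.~Mund, \emph{The spin-statistics theorem for anyons and plektons in $d=2+1$}, Commun. Math. Phys. \textbf{286} (2009), 1159--1180.
\bibitem{MuCPT} J.~Mund, \emph{The CPT and Bisognano-Wichmann theorems for anyons and plektons in $d=2+1$}, arXiv:0902.4434.
\bibitem{Pla} M.~Plaschke, \emph{Wedge local deformations of charged fields leading to anyonic commutation relations}, arXiv:1208.6141.
\bibitem{Red} A.N.~Redlich, \emph{Gauge noninvariance and parity nonconservation of three-dimensional fermions}, Phys. Rev. Lett. \textbf{52} (1984), 18--21.
\bibitem{BSimon} B.~Simon, \emph{Trace ideals and their applications}, second ed., American Mathematical Society, 2005.
\bibitem{JSimon} J.~Simon, \emph{On the integrability of representations of finite dimensional real Lie algebras}, Commun. Math. Phys. \textbf{28} (1972), 39--46.
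\bibitem{Tal} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. \textbf{6} (1996), 587--600.
\bibitem{Wil} F.~Wilczek, \emph{Quantum mechanics of fractional-spin particles}, Phys. Rev. Lett. \textbf{49} (1982), 957--959.
\end{thebibliography}
\end{document}
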